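\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsfonts,amssymb,booktabs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\BC{{\mathbb C}}
\newcommand\CA{{\mathcal A}}
\newcommand\CC{{\mathcal C}}
\newcommand\CF{{\mathcal F}}
\newcommand\CH{{\mathcal H}}
\newcommand\CR{{\mathcal R}}
\newcommand\CV{{\mathcal V}}
\newcommand\CX{{\mathcal X}}
\newcommand\CZ{{\mathcal Z}}
\newcommand\bc{{\mathbf c}}
\newcommand\eu{{\mathrm{eu}}}
\DeclareMathOperator\Cov{Cov}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\Sym{Sym}

\begin{document}

\title{Restricting covariants of unitary reflection groups}
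\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Reflection arrangements, unitary reflection groups, covariants, free arrangements, Orlik--Solomon exponents}
\subjclass[2020]{Primary 20F55; Secondary 13A50, 52C35}

\begin{abstract}
Let $G$ be a finite unitary reflection group acting on $V$, and let $X$ be an intersection of reflecting hyperplanes. By restricting covariants, we attach to each representation of $G$ a module of polynomial maps on $X$. We prove that this module is always free, that it is cut out by divisibility conditions along the hyperplanes of the restricted arrangement, and that its degrees are given by a recursion in the character ring of $G$. For $X=V$ we recover Chevalley's theorem. For the exterior powers of $V^*$ we obtain the logarithmic forms of the restricted arrangement. The results include a formula of Lehrer--Shoji type for the Orlik--Solomon exponents of every unitary reflection group, and they answer the request of Hoge and R\"ohrle for a uniform proof that reflection arrangements are hereditarily free. Neither the classification nor a computer is used.
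\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a finite group generated by unitary reflections of a complex vector space $V$, let $\CA$ be its set of reflecting hyperplanes, and let $X$ be a \emph{flat}, that is, an intersection of members of $\CA$. Write $Z_X$ for the subgroup fixing every point of $X$, write $C_X$ for the group of transformations of $X$ induced by the elements of $G$ that preserve $X$, and put
\[
\CA^X=\{\,H\cap X\mid H\in\CA,\ X\not\subseteq H\,\}.
\]
By Chevalley's theorem \cite{Che}, the covariants of any representation of $G$ form a free module over the invariants. This is what makes $\CA$ a free arrangement and determines its exponents \cite[Ch.~6]{OT}. We ask what remains of this picture on $X$.

Douglass and R\"ohrle \cite{DR}, and Amend, Berardinelli, Douglass, and R\"ohrle \cite{ABDR}, determined when every $C_X$-invariant on $X$ extends to a $G$-invariant on $V$. In that case $C_X$ is a reflection group with arrangement $\CA^X$, so the whole picture reappears on $X$. In general $\CA^X$ is not a reflection arrangement, but it still behaves like one. Its characteristic polynomial has integer roots \cite{OS}, called the Orlik--Solomon exponents of $X$, and it is free, as Orlik and Terao conjectured \cite[Conjecture~6.90]{OT}. Both facts were found case by case, and both enter the proofs in \cite{ABDR}. The last cases of the conjecture were settled by computer by Hoge and R\"ohrle \cite{HR}, who asked for a uniform and conceptual proof.

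Our main result, Theorem~\ref{thm:main}, is a version of Chevalley's theorem that holds on every flat and for every representation $U$ of $G$. It produces a free $\BC[X]$-module $K_X(U)$, generated by restrictions of covariants and described by conditions along the hyperplanes of $\CA^X$. Theorem~\ref{thm:char} computes the degrees of these modules from a grading on the permutation character of $G$ on $G/Z_X$. The logarithmic forms of $\CA^X$ arise from the exterior powers of $V^*$. The freeness of $\CA^X$, which as a statement is due to \cite{HR} and its predecessors, is thus one instance of a general theorem. The Orlik--Solomon exponents are the degrees in which $V$ occurs in the graded character, counted from the trivial representation.

For Weyl groups, results of this kind come from Lie theory. Broer \cite{Bro} and Douglass \cite{Dou} proved uniformly that $\CA^X$ is free. The permutation character is graded by the cohomology of a Springer fibre \cite{Lus}. The work of Lehrer and Shoji \cite{LS}, Spaltenstein \cite{Spa}, and Sommers \cite{Som} shows that the occurrences of the exterior powers of $V$ in this cohomology are governed by the Orlik--Solomon exponents. A general reflection group has no Lie algebra. As far as we know, no uniform construction or proof was available beyond Weyl groups, even for finite Coxeter groups.

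We use finite dimensional Hermitian geometry instead. We place the dual of the coinvariant algebra of $Z_X$ at each point of the orbit of a generic $v\in X$, choose the best Hermitian metric on the resulting module, and let $v$ tend to $0$. The limit bounds the number of generators of our modules by their rank. Comparing the rate of degeneration at $0$ with the rates along the hyperplanes of $\CA^X$ then identifies the modules.

Several ideas are borrowed. The metrics are those of Kempf--Ness and King \cite{Kin}, applied to equivariant commuting matrices as in \cite{SI}. Proposition~\ref{pro:curv} is a form of the identity behind Griffeth's recent proof of the $n!$ theorem \cite{Gri1}, which he has developed for quaternionic reflection groups in \cite{Gri2}. Proposition~\ref{pro:dirac} is a Hermitian form of the formula for the square of the Dirac operator of a Cherednik algebra \cite{Ciu}. We prove both in the form we need and claim no novelty for them. Expressing the orthogonality of Green functions as the vanishing of $\Ext$ groups is Kato's idea \cite{Kat}. The passage from two sets of variables to one imitates the way in which the modules of Garsia and Procesi \cite{GP} sit in those of Garsia and Haiman \cite{GH}.

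The results are stated in \S\ref{sec:state}, and \S\ref{sec:prelim} contains reductions. The degeneration is carried out in \S\ref{sec:bal}. Freeness and the character formula are proved in \S\ref{sec:free}, and the local description in \S\ref{sec:local}. An example is worked out in an appendix.

\section{Statement of the main results}\label{sec:state}

Representations of finite groups are complex and finite dimensional. For a $G$-module $U$, let $\Cov_G(U)=(\BC[V]\otimes U)^G$ be the space of equivariant polynomial maps $V\to U$. Put $R=\BC[X]$. For $Y\in\CA^X$, let $\alpha_Y\in R$ be a linear form with kernel $Y$.

For $H\in\CA$ the group $Z_H$ is cyclic, say of order $r_H$. Let $e_{H,j}\in\BC Z_H$ be the idempotent of the character $\det^j$, where $j\in\mathbb Z/r_H$. A \emph{weight} is a family of integers $k_{H,j}$, constant on $G$-orbits of hyperplanes, such that
\[
k_{H,0}=0\qquad\text{and}\qquad k_{H,j}>0\quad\text{for }j\ne0 .
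\]
The \emph{standard weight} is $k_{H,j}=j$ for $0\le j<r_H$. Fix a weight. The element
\[
\bc=\bc_G=\sum_{H\in\CA}\sum_j k_{H,j}\,e_{H,j}
\]
is central in $\BC G$. It acts on an irreducible module $E$ by a rational number $c(E)\ge0$, which is zero only when $E$ is trivial. This is the $c$-function familiar from Cherednik algebras. For the standard weight, $c(E)$ is the average degree of a homogeneous basis of $\Cov_G(E)$ over the invariants \cite{Gut}. Define
\[
c_X=c_X(G)=\max\{\,c(E)\mid E\text{ irreducible},\ E^{Z_X}\ne0\,\},
\]
and call an irreducible module $E$ \emph{extremal} for $(G,X)$ if $E^{Z_X}\neq0$ and $c(E)=c_X$.

Given a $G$-module $U$, let
\[
K_X(U)=K_X^G(U)\subseteq R\otimes U^{Z_X}
\]
be the graded $R$-module generated by the maps
\[
X\to U^{Z_X},\qquad v\mapsto(\lambda\otimes1)\,\phi(v),
\]
where $E$ is extremal, $\phi\in\Cov_G(E\otimes U)$, and $\lambda\in(E^*)^{Z_X}$.

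For $Y\in\CA^X$, the group $Z_Y$ is a reflection group and inherits the weight. The subspace $X$ is one of its flats, with pointwise stabilizer $Z_X$ and restricted arrangement $\{Y\}$. So $c_X(Z_Y)$ and $K_X^{Z_Y}(U)$ are defined. Since $Z_Y$ fixes $Y$, the module $K_X^{Z_Y}(U)$ is generated by maps of the form $\alpha_Y^{\,j}u$ with $u\in U^{Z_X}$. Belonging to it means that the coordinates of a map, in a suitable basis of $U^{Z_X}$, are divisible by prescribed powers of $\alpha_Y$.

Let $\Omega^p(\CA^X)$ be the module of rational $p$-forms on $X$ with logarithmic poles along $\CA^X$, graded so that constant forms have degree $0$. The module $\Omega^1(\CA^X)$ is dual to the module of logarithmic derivations \cite[Ch.~4]{OT}. We identify $(\bigwedge^pV^*)^{Z_X}$ with $\bigwedge^pX^*$ (see \S\ref{sec:local}).

\begin{theorem}\label{thm:main}
Let $G$ be a unitary reflection group, let $X$ be a flat, and fix a weight.
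\begin{enumerate}
\item For every $G$-module $U$, the $R$-module $K_X(U)$ is free of rank $\dim U^{Z_X}$.
\item Inside $R\otimes U^{Z_X}$ we have $K_X(U)=\bigcap_{Y\in\CA^X}K_X^{Z_Y}(U)$.
\item We have $K_X(\BC)=\delta_XR$, where $\delta_X=\prod_{Y\in\CA^X}\alpha_Y^{d_Y}$ with all $d_Y\ge1$, and
\[
K_X(\textstyle\bigwedge^pV^*)=\delta_X\,\Omega^p(\CA^X)\qquad\text{for all }p .
\]
\item If $U$ is a Galois conjugate of $V$, then $\delta_X^{-1}K_X(\bigwedge^pU)$ is the $p$th exterior power of the free module $\delta_X^{-1}K_X(U)$.
\end{enumerate}
\end{theorem}

For $X=V$ and the standard weight, the only extremal module is $\det^{-1}$. Then $K_V(U)$ is generated by $\Cov_G(\det^{-1}\otimes\, U)$, and (1) is the freeness of covariants.

The degrees are found as follows. For a virtual character $\chi$, let $\chi_<$ be the result of deleting all irreducible constituents $E$ with $c(E)\ge c_X$. Put $\ell_d=0$ for $d<0$, let $\ell_0$ be the part of $\Ind_{Z_X}^G1$ made up of the extremal constituents, and define
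\begin{equation}\label{eq:rec}
\ell_d=\Big(\sum_{i\ge1}(-1)^{i-1}\,[\textstyle\bigwedge^iV^*]\cdot\ell_{d-i}\Big)_{<}\qquad\text{for }d>0 .
\end{equation}

\begin{theorem}\label{thm:char}
Each $\ell_d$ is the character of a representation, and $\sum_d\ell_d=\Ind_{Z_X}^G1$. A homogeneous basis of $K_X(U)$ has exactly $\langle\ell_d,U^*\rangle$ elements of degree $d$.
\end{theorem}

For the symmetric group, $\sum_d\ell_dq^d$ is the modified Hall--Littlewood function $\sum_\mu K_{\mu\lambda}(q)\chi^\mu$, where $Z_X$ is the Young subgroup of type $\lambda$. Indeed, that function satisfies \eqref{eq:rec} by its two triangularity properties \cite[Ch.~III]{Mac}. For other Weyl groups the $\ell_d$ may depend on the weight, and we do not assert that they are Springer characters. The two theorems immediately give the following.

\begin{corollary}\label{cor:os}
The arrangement $\CA^X$ is free. If $b_1,\dots,b_{\dim X}$ are its exponents, then
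\[
\sum_{d,p}\big\langle\ell_d,\textstyle\bigwedge^pV\big\rangle\,q^du^p=q^{\deg\delta_X}\displaystyle\prod_{i=1}^{\dim X}\big(1+uq^{-b_i}\big).
\]
In particular, the trivial character occurs in degree $\deg\delta_X$, and $V$ occurs in the degrees $\deg\delta_X-b_i$.
\end{corollary}

Part (2) of Theorem~\ref{thm:main} rests on a statement about characters. Its second half says that induction truncated by $c$ is transitive from $Z_X$ through $Z_Y$ to $G$.

\begin{theorem}\label{thm:add}
We have $c_X(G)=\sum_{Y\in\CA^X}c_X(Z_Y)$. Moreover, for $Y\in\CA^X$, an irreducible $Z_Y$-module with a nonzero $Z_X$-fixed vector is extremal for $(Z_Y,X)$ if and only if it occurs in a module that is extremal for $(G,X)$.
\end{theorem}

Other weights give information even when $X=V$. For $U=V$ the next corollary is Terao's theorem that $\CA$ is free. If $G$ has reflections of order greater than two, the module in question is in general larger than the one generated by $\Cov_G(U)$.

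\begin{corollary}\label{cor:strata}
For every $G$-module $U$, the polynomial maps $\phi\colon V\to U$ such that $\phi(H)\subseteq U^{Z_H}$ for all $H\in\CA$ form a free $\BC[V]$-module.
\end{corollary}

\section{Reductions and preliminary results}\label{sec:prelim}

From now on $n=\dim V$, $P=Z_X$, $S=\BC[V]$, and $A=S\rtimes G$. The ideals generated by the linear forms in $S$ and $R$ are $S_+$ and $R_+$. Let $X^\circ$ be the complement in $X$ of the hyperplanes of $\CA^X$. We use two facts about reflection groups, both of which have uniform proofs.
\begin{itemize}
\item The stabilizer of each point of $X^\circ$ is $P$, and $P$ is generated by the reflections it contains \cite{Ste}.
\item The coinvariant algebra of a reflection group affords the regular representation \cite{Che}.
\end{itemize}

\subsection*{Reduction to a single module}

Let $T=\BC G\otimes_{\BC P}R$, where $P$ acts trivially on $R$. It is a graded $A$-module, with
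\[
f\cdot(g\otimes r)=g\otimes(g^{-1}f)|_X\,r\qquad(f\in S).
\]
This action commutes with that of $R$, and $T$ is free of rank $|G:P|$ over $R$. Let $e\in\BC G$ be the sum of the central idempotents of the extremal modules, and put
\[
K=S\cdot eT\subseteq T .
\]
This is a graded submodule for both $A$ and $R$.

\begin{lemma}\label{lem:K}
For every $G$-module $U$ we have $(U\otimes K)^G\cong K_X(U)$ as graded $R$-modules. After localization at any point of $X^\circ$, we have $K=T$ and $K_X(U)=R\otimes U^P$.
\end{lemma}

\begin{proof}
Taking the component in $U\otimes(1\otimes R)$ identifies $(U\otimes T)^G$ with $R\otimes U^P$. In particular $\Hom_G(E,T)=R\otimes(E^*)^P$. Now $K$ is the image of the $G$-map
\[
\bigoplus_{E\text{ extremal}}S\otimes E\otimes\Hom_G(E,T)\longrightarrow T .
\]
Tensor with $U$ and take invariants. Then $\phi\otimes\lambda$, with $\phi\in\Cov_G(E\otimes U)$ and $\lambda\in(E^*)^P$, is sent to $(\lambda\otimes1)\phi|_X$. This proves the first claim.

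The fibre of $T$ at $v\in X^\circ$ is the space of functions on the orbit $Gv$, which is a simple $A$-module. It is not killed by $e$, so $K$ maps onto it. Nakayama's lemma gives the second claim.
\end{proof}

\begin{lemma}\label{lem:loc}
Let $w\in V$ have stabilizer $Q$, and let $S_w$ be the local ring of $V$ at $w$. For every $G$-module $U$, the spaces $\Cov_G(U)$ and $\Cov_Q(U)$ generate the same submodule of $S_w\otimes U$.
\end{lemma}

\begin{proof}
Let $\phi\in\Cov_Q(U)$ and $j\ge1$. Choose $h\in S^Q$ such that $h-1$ vanishes to order $j$ at $w$ and $h$ vanishes to order $j$ at the other points of $Gw$. Then $\sum_{g\in G/Q}g(h\phi)$ lies in $\Cov_G(U)$ and agrees with $\phi$ to order $j$ at $w$. Now apply Krull's intersection theorem.
\end{proof}

\subsection*{The stability parameter}

Since $k_{H,0}=0$, we can write $\bc=\sum_sc_s(1-s)$, where $s$ runs over the reflections of $G$. Put
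\[
n_G=\sum_sc_s=\sum_{H\in\CA}\frac1{r_H}\sum_jk_{H,j},\qquad \theta_s=c_s\big(1-\det(s)^{-1}\big).
\]
Thus $\bc$ has trace $|G|n_G$ on $\BC G$. Evaluating on the characters of each $Z_H$ shows that
\begin{equation}\label{eq:theta}
\theta=\theta_G:=\sum_s\theta_s\,s=\sum_{H\in\CA}\sum_j(k_{H,j-1}-k_{H,j})\,e_{H,j}.
\end{equation}
The element $\theta$ is central and has trace $0$ on $\BC G$. It is self-adjoint in every unitary representation, so $\theta_{s^{-1}}=\overline{\theta_s}$.

Let $Q$ be the pointwise stabilizer of a flat. The part of $\theta_G$ supported on $Q$ is $\theta_Q$. Hence, for a $Q$-module $N$ and $\xi\in\End_Q(N)$,
\begin{equation}\label{eq:ind}
\Tr\big(\theta_G\,(1\otimes\xi)\mid\BC G\otimes_{\BC Q}N\big)=|G:Q|\,\Tr(\theta_Q\,\xi\mid N).
\end{equation}

Let $\CC=\bigoplus_j\CC_j$ be the quotient of $\Sym(V)$ by the ideal generated by the $P$-invariants of positive degree. Let $\CH=\bigoplus_j\CH_j$ be its dual, with $\CH_j=\CC_j^*$. This is a module for $\Sym(V)\rtimes P$, and it is the regular representation of $P$. Vectors in $V$ lower the degree by one, and vectors in $X$ act as zero. Let $\Delta$ be the operator that multiplies $\CH_j$ by $j$.

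\begin{lemma}\label{lem:H}
If $N$ is a submodule of $\CH$ with $0\ne N\ne\CH$, then $\Tr(\theta_P\mid N)>0$. Moreover $\Tr(\theta_P\Delta\mid\CH)=-|P|\,n_P$.
\end{lemma}

\begin{proof}
Write $N=(\CC/I)^*$, where $I$ is a $P$-stable ideal. Let $H\in\CA$ contain $X$, put $r=r_H$, and let $\beta$ be a nonzero vector orthogonal to $H$. For $0\le i<r$ we have $e_{H,i}\CC=\beta^{\,i}\CC^{Z_H}$. So the numbers $a_i=\dim e_{H,i}(\CC/I)$ satisfy $a_0\ge a_1\ge\dots\ge a_{r-1}$. By \eqref{eq:theta}, the contribution of $H$ to $\Tr(\theta_P\mid N)$ is
\begin{equation}\label{eq:contr}
\sum_{j=1}^{r-1}k_{H,j}\,(a_{r-j-1}-a_{r-j})\ \ge\ 0 .
\end{equation}

Suppose that all contributions vanish and that $I\ne0$. Then for every $H$ and $0\le i<r$, multiplication by $\beta^{\,i}$ is injective on $(\CC/I)^{Z_H}$. Take the least $d$ for which $I'=I\cap\CC_{\le d}$ is nonzero. For $0<i<r$, an element of $e_{H,i}I'$ has the form $\beta^{\,i}f$ with $f\in\CC_{\le d-i}^{Z_H}$. Injectivity gives $f\in I$, and so $f=0$. Thus $I'$ is fixed by every reflection of $P$. It follows that $I'\subseteq\CC^P=\BC$, so $I=\CC$ and $N=0$. This proves the first claim.

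The contribution of $H$ to $\Tr(\theta_P\Delta)$ is the sum in \eqref{eq:contr}, with $a_i$ replaced by the trace of the degree operator on $e_{H,i}\CC$. Each of these spaces has dimension $|P|/r$, and $\beta$ maps each one bijectively to the next. So every difference in the sum equals $-|P|/r$.
\end{proof}

\section{Balanced modules}\label{sec:bal}

\subsection*{A variety of commuting operators}

Let $M=\BC G\otimes_{\BC P}\CH$. It is a graded $G$-module, isomorphic to $\BC G$, and its part of degree $0$ is $M_0=\Ind_P^G1$. Fix a $G$-invariant Hermitian inner product on $M$ for which the graded pieces are orthogonal. For an operator $a$ on $M$ put $\|a\|^2=\Tr(aa^*)$. Choose an orthonormal basis $y_1,\dots,y_n$ of $V$, with dual basis $x_1,\dots,x_n$.

Let $\CV$ be the space of $G$-equivariant linear maps $V^*\oplus V\to\End(M)$ under which $V^*$ preserves degrees and $V$ lowers them by one. We write a point of $\CV$ as $m=(x,y)$, and we use $x_i$ and $y_i$ also for the corresponding operators. Put
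\[
\|x\|^2=\sum_i\|x_i\|^2,\qquad\|y\|^2=\sum_i\|y_i\|^2,\qquad\|m\|^2=\|x\|^2+\|y\|^2 .
\]
Let $\CR\subseteq\CV$ be the closed subvariety on which the $2n$ operators commute and $\sum_ix_iy_i=0$. For $m\in\CR$, a \emph{submodule} is a subspace of $M$ stable under $G$ and all $x_i$ and $y_i$. The $x_i$ make $M_0$ into an $A$-module, which we denote by $W_m$. We call $m$ \emph{nilpotent} if all the $x_i$ are nilpotent.

For $v\in X$, define $m(v)\in\CV$ by
\[
x_i(g\otimes h)=x_i(gv)\,g\otimes h,\qquad y_i(g\otimes h)=g\otimes(g^{-1}y_i)h .
\]
Since $v$ acts as zero on $\CH$, we have $m(v)\in\CR$. In $m(v)$, the component $x$ is linear in $v$ and the component $y$ is independent of $v$.

The group $\Gamma$ of degree preserving automorphisms of the $G$-module $M$ is a product of general linear groups. It acts on $\CV$ and $\CR$ by conjugation. Its character
\[
\vartheta(\gamma)=\prod_{H,j}\det(\gamma\mid e_{H,j}M)^{k_{H,j-1}-k_{H,j}}
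\]
has differential $\xi\mapsto\Tr(\theta\xi)$ and is trivial on scalars. The operator
\[
\mu(m)=\sum_i\big([x_i,x_i^*]+[y_i,y_i^*]\big)
\]
is independent of the orthonormal basis and is a self-adjoint element of the Lie algebra of $\Gamma$. We call $m$ \emph{balanced} if $\mu(m)=\theta$.

We need the following facts from \cite[\S2 and Theorem~6.1]{Kin}. A \emph{semi-invariant} of level $l\ge1$ is a polynomial $f$ on $\CV$ such that $f(\gamma m)=\vartheta(\gamma)^lf(m)$. A point is \emph{semistable} if some semi-invariant is nonzero there. The semistable points form an open set $\CV^{ss}$, which has a quotient morphism $\pi$ to a quasi-projective variety. Each fibre of $\pi$ contains a unique orbit that is closed in $\CV^{ss}$, and this orbit lies in the closure of every orbit in the fibre. A balanced point is semistable, and its orbit is closed in $\CV^{ss}$.

\begin{lemma}\label{lem:stable}
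Let $v\in X^\circ$. Every submodule $N$ of $m(v)$ with $0\ne N\ne M$ satisfies $\Tr(\theta\mid N)>0$. The orbit $\Gamma m(v)$ contains a balanced point.
\end{lemma}

\begin{proof}
The spaces $g\otimes\CH$ are the joint eigenspaces of the $x_i$. So every submodule is induced from a submodule of $\CH$, and the first claim follows from Lemma~\ref{lem:H} and \eqref{eq:ind}.

The second claim is King's argument. Put $\Psi(m,\gamma)=\|\gamma m\|^2-\log|\vartheta(\gamma)|^2$. Let $\xi$ be a self-adjoint element of the Lie algebra of $\Gamma$, and split $m=\sum_\lambda m_\lambda$ into eigenvectors of $\operatorname{ad}\xi$. Then
\begin{equation}\label{eq:KN}
\Psi(m,e^{\sigma\xi})=\sum_\lambda e^{2\sigma\lambda}\|m_\lambda\|^2-2\sigma\Tr(\theta\xi).
\end{equation}
This is convex in $\sigma\in\mathbb R$, with derivative $2\Tr(\xi(\mu(m)-\theta))$ at $0$. So $\gamma m$ is balanced whenever $\gamma$ minimizes $\Psi(m,\cdot)$.

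Take $m=m(v)$, and let $\xi$ be nonzero and traceless. We claim that \eqref{eq:KN} tends to $+\infty$ with $\sigma$. This is clear if $m_\lambda\ne0$ for some $\lambda>0$. Otherwise, for each $b$, the sum $N_b$ of the eigenspaces of $\xi$ with eigenvalue at most $b$ is a submodule, and
\[
-\Tr(\theta\xi)=\int_{-\infty}^{\infty}\Tr(\theta\mid N_b)\,db>0 .
\]
This proves the claim. The set of traceless self-adjoint $\xi$ with $\Psi(m,e^\xi)\le\Psi(m,1)$ is therefore closed, star-shaped, and free of rays, so it is compact. By polar decomposition, $\Psi(m,\cdot)$ attains its minimum.
\end{proof}

\subsection*{Two identities}

If the operators $a$ and $b$ commute, then $\operatorname{ad}a$ and $\operatorname{ad}b$ commute. Both are skew for the trace form, so
\begin{equation}\label{eq:J}
\Tr\big([a,a'][b,b']\big)=\Tr\big([b,a'][a,b']\big)\qquad\text{for all }a',b' .
\end{equation}
For a reflection $s$, let $\alpha_s=\sum_ia_{s,i}x_i$ be a linear form of norm one that vanishes on its hyperplane. Put $\beta_s=\sum_i\overline{a_{s,i}}\,y_i$ and
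\[
\theta_{ij}=\sum_s\theta_s\,a_{s,i}\,\overline{a_{s,j}}\;s .
\]
On $M$ we have $\theta_{ij}^*=\theta_{ji}$.

\begin{proposition}\label{pro:curv}
If $m\in\CR$ is balanced, then for all $i$ and $j$,
\[
[x_j,x_i^*]+[y_i,y_j^*]=\theta_{ij}\qquad\text{and}\qquad[x_i,y_j^*]=[x_j,y_i^*].
\]
\end{proposition}

\begin{proof}
Put $F_{ij}=[x_j,x_i^*]+[y_i,y_j^*]$ and $B_{ij}=[x_i,y_j^*]$, so that $F_{ij}^*=F_{ji}$. Expand $\sum\Tr(F_{ij}F_{ji})$ and $\Tr(\mu(m)^2)$. By \eqref{eq:J}, the terms involving only $x$ agree, and so do those involving only $y$. Again by \eqref{eq:J}, the mixed terms are $2\sum\Tr(B_{ij}^*B_{ji})$ and $2\sum\Tr(B_{ij}^*B_{ij})$, respectively. Hence
\[
\sum_{i,j}\|F_{ij}\|^2+\sum_{i,j}\|B_{ij}-B_{ji}\|^2=\|\mu(m)\|^2=\|\theta\|^2 .
\]

Next,
\[
\sum_{i,j}\Tr(F_{ij}\theta_{ji})=\sum_s\theta_s\Tr\Big(s\big([\alpha_s,\alpha_s^*]+[\beta_s,\beta_s^*]\big)\Big).
\]
Compute $\mu(m)$ in an orthonormal basis that begins with $\beta_s$. Each remaining basis vector, and each remaining dual basis vector, gives an operator $a$ that commutes with $s$, and then $\Tr(s[a,a^*])=0$. So the displayed sum is $\sum_s\theta_s\Tr(s\mu(m))=\|\theta\|^2$.

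Finally, $M$ is the regular representation, so $\Tr(ss')=0$ unless $s'=s^{-1}$. Hence $\sum\|\theta_{ij}\|^2=|G|\sum_s|\theta_s|^2=\|\theta\|^2$. Together these three computations give
\[
\sum_{i,j}\|F_{ij}-\theta_{ij}\|^2+\sum_{i,j}\|B_{ij}-B_{ji}\|^2=0 .\qedhere
\]
\end{proof}

On $\bigwedge V^*$, let $\varepsilon_i$ be exterior multiplication by $x_i$, and let $\iota_i=\varepsilon_i^*$ be contraction with $y_i$. For $m\in\CR$, the operators
\[
\partial=\sum_ix_i\otimes\iota_i\qquad\text{and}\qquad\partial'=\sum_iy_i\otimes\varepsilon_i
\]
on $M\otimes\bigwedge V^*$ have square zero and commute with the diagonal action of $G$. Put $\Box=\partial\partial^*+\partial^*\partial$ and $\Box'=\partial'\partial'^*+\partial'^*\partial'$. Let $\bc^{\mathrm{diag}}$ be the operator by which $\bc$ acts diagonally, and define a self-adjoint operator on $M$ by
\[
\eu=\eu(m)=\sum_i(x_ix_i^*-y_i^*y_i)+\bc .
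\]

\begin{proposition}\label{pro:dirac}
If $m\in\CR$ is balanced, then
\[
\Box-\Box'=\eu\otimes1-\bc^{\mathrm{diag}},
\]
and $\eu$ commutes with $G$ and with all $x_i$ and $y_i$.
\end{proposition}

\begin{proof}
The Clifford relations give
\[
\Box=\sum_ix_ix_i^*\otimes1-\sum_{i,j}[x_j,x_i^*]\otimes\varepsilon_i\iota_j,\qquad
\Box'=\sum_iy_i^*y_i\otimes1+\sum_{i,j}[y_i,y_j^*]\otimes\varepsilon_i\iota_j .
\]
The operator $\Pi_s=\sum_{i,j}a_{s,i}\overline{a_{s,j}}\,\varepsilon_i\iota_j$ is the orthogonal projection onto $\alpha_s\wedge\bigwedge V^*$. The reflection $s$ acts on $\bigwedge V^*$ as $1-(1-\det(s)^{-1})\Pi_s$, so $\theta_s\Pi_s=c_s(1-s)$ there. Hence
\[
\sum_{i,j}\theta_{ij}\otimes\varepsilon_i\iota_j=\sum_sc_s(s\otimes1-s\otimes s)=\bc^{\mathrm{diag}}-\bc\otimes1 .
\]
The formula now follows from the first identity of Proposition~\ref{pro:curv}.

We have $\partial\partial'+\partial'\partial=\sum_ix_iy_i\otimes1=0$. By the second identity of Proposition~\ref{pro:curv},
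\[
\partial\partial'^*+\partial'^*\partial=\sum_{i,j}[x_i,y_j^*]\otimes\iota_i\iota_j=0 .
\]
From these relations and their adjoints, $\partial$ and $\partial'$ commute with both $\Box$ and $\Box'$. They also commute with $\bc^{\mathrm{diag}}$, hence with $\eu\otimes1$. So $\eu$ commutes with every $x_i$ and $y_i$. It clearly commutes with $G$.
\end{proof}

\begin{lemma}\label{lem:bound}
Every balanced $m\in\CR$ satisfies $\|y\|^2=|G|\,n_P$. A set of balanced points of $\CR$ on which the eigenvalues of the $x_i$ are bounded is itself bounded.
\end{lemma}

\begin{proof}
The degree operator $\Delta$ of $M$ satisfies $[\Delta,x_i]=0$ and $[\Delta,y_i]=-y_i$. So $\Tr(\Delta\mu(m))=-\|y\|^2$, and the first claim follows from Lemma~\ref{lem:H} and \eqref{eq:ind}.

Suppose that $\|x\|\to\infty$ along a sequence in the given set. A subsequence of $x/\|x\|$ converges to a nonzero tuple of commuting nilpotent operators $u_i$ with $\sum_i[u_i,u_i^*]=0$. By \eqref{eq:J}, $\sum_{i,j}\|[u_i,u_j^*]\|^2=0$. So the $u_i$ are normal and nilpotent, hence zero. This is a contradiction.
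\end{proof}

\subsection*{The degeneration}

Let $\CX$ be the union of the orbits $\Gamma m(v)$ with $v\in X^\circ$. Let $\CF\subseteq\CR$ be the closure, in the classical topology, of the set of balanced points of $\CX$.

At a balanced point of $\CX$, the eigenspaces of $\eu$ are submodules, and the traces of $\theta$ on them add up to zero. By Lemma~\ref{lem:stable} there is only one eigenspace. By continuity, every $m\in\CF$ is balanced and has scalar $\eu$. Taking traces and using Lemma~\ref{lem:bound}, we find that
\begin{equation}\label{eq:eu}
\|x\|^2=|G|\,(\eu-n_G+n_P)\qquad\text{for }m\in\CF .
\end{equation}

\begin{proposition}\label{pro:nil}
Let $m\in\CF$ be nilpotent and put $W=W_m$. Then $\eu=c_X$ and $S_+W=(1-e)W$. Every irreducible constituent $E$ of $\Tor^S_i(W,\BC)$, for any $i$, has $c(E)\ge c_X$.
\end{proposition}

\begin{proof}
The $y_i$ kill $M_0$, so $\sum_ix_ix_i^*=\eu-\bc$ on $W$. The left side is positive semidefinite, and its kernel is the orthogonal complement of $S_+W$. This kernel is nonzero because $m$ is nilpotent. So $\eu$ is the largest eigenvalue of $\bc$ on $\Ind_P^G1$, which is $c_X$, and the kernel is $eW$.

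The subspace $W\otimes\bigwedge V^*$ is stable under $\partial$ and $\partial^*$. With the differential $\partial$, it is the Koszul complex that computes $\Tor^S_\bullet(W,\BC)$. Its homology is isomorphic, as a $G$-module, to the kernel of $\Box$ on it. If $w\ne0$ lies in the $E$-isotypic part of this kernel, then Proposition~\ref{pro:dirac} gives
\[
0\le\langle\Box'w,w\rangle=(c(E)-c_X)\langle w,w\rangle .\qedhere
\]
\end{proof}

\begin{proposition}\label{pro:deg}
Let $v\in X^\circ$ and put $\nu_G=|G|\,(c_X-n_G+n_P)$. There are a sequence of positive numbers $t$ tending to $0$ and elements $\gamma_t\in\Gamma$ with the following properties.
\begin{enumerate}
\item The points $\gamma_t\,m(tv)$ converge to a nilpotent point $\overline m\in\CF$.
\item The numbers $t^{\nu_G}|\vartheta(\gamma_t)|$ converge to a positive number.
\end{enumerate}
Moreover, there is a semi-invariant $f$, of some level $l$ and homogeneous of degree $l\nu_G$ in $x$, such that $f(m(v))\ne0$.
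\end{proposition}

\begin{proof}
For $0<t\le1$ choose $\gamma_t$ so that $m_t=(x^t,y^t)=\gamma_tm(tv)$ is balanced. The eigenvalues of the $x^t_i$ tend to $0$ with $t$. By Lemma~\ref{lem:bound} the $m_t$ are bounded, so along some sequence $t\to0$ they converge to a nilpotent point $\overline m\in\CF$. By Proposition~\ref{pro:nil} and \eqref{eq:eu}, every such limit has $\|x\|^2=\nu_G$. Hence $\|x^t\|^2\to\nu_G$ as $t\to0$.

Put $\psi(t)=\|m_t\|^2-\log|\vartheta(\gamma_t)|^2$. For $t<t'$, let $\tau=t'/t$ and write $\gamma_{t'}\gamma_t^{-1}=ue^\xi$ with $u$ unitary and $\xi$ self-adjoint. As in \eqref{eq:KN}, the function
\[
h(\sigma)=\big\|e^{\sigma\xi}\cdot(\tau^\sigma x^t,y^t)\big\|^2-2\sigma\Tr(\theta\xi)
\]
is convex, and $h(1)-h(0)=\psi(t')-\psi(t)$. The points reached at $\sigma=0$ and $\sigma=1$ are $m_t$ and $u^{-1}m_{t'}$, and both are balanced. So only the factor $\tau^\sigma$ contributes to the derivative at these points:
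\[
h'(0)=\|x^t\|^2\log\tau^2,\qquad h'(1)=\|x^{t'}\|^2\log\tau^2 .
\]
Convexity gives
\[
\|x^t\|^2\le\frac{\psi(t')-\psi(t)}{\log t'^2-\log t^2}\le\|x^{t'}\|^2 .
\]
Letting first $t$ and then $t'$ tend to $0$, we get $\psi(t)/\log t^2\to\nu_G$. Since the $m_t$ are bounded,
\begin{equation}\label{eq:rate}
\log|\vartheta(\gamma_t)|/\log t\longrightarrow-\nu_G .
\end{equation}

The point $\overline m$ is balanced, so some semi-invariant $f$, of level $l$ say, is nonzero at $\overline m$. The action of $\Gamma$ commutes with scaling $x$. We may therefore take $f$ homogeneous in $x$, say of degree $d$. Along our sequence,
\[
\vartheta(\gamma_t)^l\,t^d\,f(m(v))=f(m_t)\longrightarrow f(\overline m)\ne0 .
\]
So $f(m(v))\ne0$. Comparing with \eqref{eq:rate} gives $d=l\nu_G$, and (2) follows.
\end{proof}

\section{Freeness and the character formula}\label{sec:free}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
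Let $W=W_{\overline m}$, with $\overline m$ as in Proposition~\ref{pro:deg}. As a $G$-module, $W$ is $\Ind_P^G1$, which is also the degree $0$ part $T_0$ of $T$.

Put $N=K/R_+K$. This is a finite dimensional graded $A$-module. It is generated by $N_0=eT_0$, so $N_{>0}=S_+N$. We have $eK\subseteq eT=R\cdot eT_0$, and $eT_0\subseteq K$. So $e$ kills $N_{>0}$. All constituents of $T$ occur in $\Ind_P^G1$. Therefore every constituent $E$ of $N_{>0}$ has $c(E)<c_X$.

If an $A$-module $N'$ is killed by $S_+$, then a projective resolution of $W$ over $A$ shows that
\[
\Ext^i_A(W,N')=\Hom_G\big(\Tor_i^S(W,\BC),N'\big).
\]
By Proposition~\ref{pro:nil}, this vanishes when $N'$ is one of the graded pieces of $N_{>0}$. Hence $\Ext^1_A(W,N_{>0})=0$. By the same proposition, there is a surjection of $A$-modules
\[
W\longrightarrow W/S_+W\cong eT_0\cong N/N_{>0}.
\]
It therefore lifts to a map $W\to N$, which is onto by Nakayama's lemma. So
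\[
\dim K/R_+K\le\dim W=|G:P| .
\]

By Lemma~\ref{lem:K}, the graded $R$-module $K$ has rank $|G:P|$, and we have just shown that it is generated by that many elements. So $K$ is free, and $W\to N$ is an isomorphism. Finally, $K_X(U)\cong(U\otimes K)^G$ is a graded direct summand of $U\otimes K$, so it is free. Its rank is given by Lemma~\ref{lem:K}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
We keep the notation. A homogeneous basis of $K_X(U)$ has $\dim(U\otimes N_d)^G$ elements of degree $d$, and $N\cong\Ind_P^G1$ as a $G$-module. So it suffices to show that $N_d$ has character $\ell_d$. This holds for $d=0$.

Let $d>0$. The part of degree $d$ of the Koszul complex of $N$ has terms $N_{d-i}\otimes\bigwedge^iV^*$. Since $N\cong W$, Proposition~\ref{pro:nil} shows that its homology has no constituent $E$ with $c(E)<c_X$. Hence
\[
\Big(\sum_{i\ge0}(-1)^i\,[\textstyle\bigwedge^iV^*]\cdot[N_{d-i}]\Big)_<=0 .
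\]
As $[N_d]_<=[N_d]$, this is the recursion \eqref{eq:rec}.
\end{proof}

\section{The hyperplanes of the restricted arrangement}\label{sec:local}

Everything proved so far applies to $Q=Z_Y$ in place of $G$, for each $Y\in\CA^X$. We mark the resulting objects with $Q$. Let $Y^\circ$ be the set of points of $Y$ with stabilizer $Q$.

A hyperplane of $\CA$ that does not contain $X$ contains exactly one $Y\in\CA^X$. Hence
\begin{equation}\label{eq:sum}
\bc_G-\bc_P=\sum_{Y\in\CA^X}(\bc_{Z_Y}-\bc_P),\qquad n_G-n_P=\sum_{Y\in\CA^X}(n_{Z_Y}-n_P).
\end{equation}

\subsection*{Proof of Theorem~\ref{thm:add}}

\emph{Step 1: one inequality.} Let $E$ be extremal for $(G,X)$, with an invariant inner product, and let $a\in E^P$ be a unit vector. The self-adjoint operator $\bc_{Z_Y}$ preserves $E^P$, and its eigenvalues there are at most $c_X(Z_Y)$. Since $\bc_Pa=0$, equation \eqref{eq:sum} gives
\begin{equation}\label{eq:easy}
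c_X(G)=\sum_Y\langle\bc_{Z_Y}a,a\rangle\le\sum_Yc_X(Z_Y).
\end{equation}
Put $\nu_Y=|G:Z_Y|\,\nu_{Z_Y}=|G|\,(c_X(Z_Y)-n_{Z_Y}+n_P)$. By \eqref{eq:sum}, the inequality \eqref{eq:easy} is equivalent to $\nu_G\le\sum_Y\nu_Y$.

\emph{Step 2: the other inequality.} Let $f$ and $l$ be as in Proposition~\ref{pro:deg}. Then $f_X(v)=f(m(v))$ is a nonzero homogeneous polynomial on $X$ of degree $l\nu_G$.

Fix $Y$, put $Q=Z_Y$, and choose $u\in X\setminus Y$. Proposition~\ref{pro:deg}, applied to $Q$ and $u$, gives a sequence $t\to0$, elements $\gamma_t^Q$, and a limit $\overline m^Q$. We have $M=\BC G\otimes_{\BC Q}M^Q$. For $w\in Y$, define $I_w\colon\CV^Q\to\CV$ by adding the scalar $x_i(w)$ to each operator $x_i$ and then inducing from $Q$ to $G$. The first operation respects equivariance because $Q$ fixes $w$. We have $I_w(m^Q(tu))=m(w+tu)$. So with $\gamma_t=1\otimes\gamma_t^Q$,
\begin{equation}\label{eq:mw}
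\gamma_t\,m(w+tu)\longrightarrow m_w:=I_w(\overline m^Q).
\end{equation}
By \eqref{eq:ind}, and because $\Gamma^Q$ is connected, $\vartheta(\gamma_t)=\vartheta^Q(\gamma_t^Q)^{|G:Q|}$. Apply $f$ to \eqref{eq:mw} and use Proposition~\ref{pro:deg}(2). We obtain a constant $C>0$ such that
\begin{equation}\label{eq:order}
|f(m_w)|=C\lim t^{-l\nu_Y}\,|f_X(w+tu)|\qquad\text{for all }w\in Y .
\end{equation}
In particular the limit is finite, so $f_X$ vanishes along $Y$ to order at least $l\nu_Y$. Summing over $Y$ gives $\nu_G\ge\sum_Y\nu_Y$.

So equality holds in \eqref{eq:easy}, which proves the first assertion of the theorem. It follows that $\bc_{Z_Y}$ acts on $E^P$ by the scalar $c_X(Z_Y)$. Thus every $Z_Y$-constituent of $E$ that has a nonzero $P$-fixed vector is extremal for $(Z_Y,X)$. It also follows that $f_X$ is a nonzero multiple of $\prod_Y\alpha_Y^{l\nu_Y}$. By \eqref{eq:order}, $f(m_w)\ne0$ for $w\in Y^\circ$.

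\emph{Step 3: every extremal $Q$-module occurs.} We first claim that if $m$ is a semistable point in the closure of $\CX$, then the closure of $\Gamma m$ meets $\CF$. Write $m$ as a limit of points $m^{(i)}\in\CX$, and choose a balanced point in each orbit $\Gamma m^{(i)}$. By Lemma~\ref{lem:bound}, a subsequence of these converges to some $m'\in\CF$. Both $m$ and $m'$ are semistable, so $\pi(m)=\pi(m')$ by continuity. The orbit of $m'$ is closed in $\CV^{ss}$, so it lies in the closure of $\Gamma m$. This proves the claim.

Now let $\sigma$ be extremal for $(Q,X)$. Let $\CZ$ be the set of $m\in\CR$ for which the $A$-module $W_m$ has a quotient that is isomorphic to $\Ind_Q^G\sigma$ as a $G$-module. This set is stable under $\Gamma$ and under scaling $x$. It is closed, since the possible kernels form a product of Grassmannians.

Fix $w\in Y^\circ$ and write $m_w=(x,y)$. By Proposition~\ref{pro:nil} for $Q$, the module attached to $\overline m^Q$ has $\sigma$ as a quotient. So $m_w\in\CZ$. By \eqref{eq:mw}, the point $m_w$ lies in the closure of $\CX$. For $\rho>0$, the point $(\rho x,y)$ therefore lies in $\CZ$ and in the closure of $\CX$, and $f$ does not vanish there. By the claim, the closure of its orbit contains a point of $\CZ\cap\CF$. The eigenvalues of the $x_i$ at this point are $O(\rho)$. Letting $\rho\to0$ and using Lemma~\ref{lem:bound}, we find a nilpotent point $m\in\CZ\cap\CF$.

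By Proposition~\ref{pro:nil} and Nakayama's lemma, $W_m$ is generated by $eW_m$. So $e$ does not kill any nonzero quotient of $W_m$. Thus $\Ind_Q^G\sigma$ contains an extremal module $E$, and $\sigma$ occurs in $E$ by Frobenius reciprocity. \qed

\subsection*{Completion of the proof of Theorem~\ref{thm:main}}

Let $Y\in\CA^X$, $Q=Z_Y$, and $w\in Y^\circ$. By Lemma~\ref{lem:loc}, the localization of $K_X(U)$ at $w$ does not change if we let $\phi$ run over $\Cov_Q(E\otimes U)$ in its definition. Decompose each extremal $E$ into irreducible $Q$-modules. Only the summands with a nonzero $P$-fixed vector contribute. By Theorem~\ref{thm:add}, the summands that arise in this way are exactly the extremal modules for $(Q,X)$. So $K_X(U)$ and $K_X^Q(U)$ have the same localization at $w$. Together with Lemma~\ref{lem:K}, this shows that for a prime $\mathfrak p$ of height one in $R$,
\begin{equation}\label{eq:ht1}
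K_X(U)_{\mathfrak p}=
\begin{cases}
K_X^{Z_Y}(U)_{\mathfrak p}&\text{if $\mathfrak p=(\alpha_Y)$ with $Y\in\CA^X$,}\\
R_{\mathfrak p}\otimes U^P&\text{otherwise.}
\end{cases}
\end{equation}
The modules $K_X(U)$ and $K_X^{Z_Y}(U)$ are free, so each is the intersection of its localizations at the primes of height one. This proves (2).

It remains to compute the modules $K_X^Q$. Since $Q\ne P$, the module $\Ind_P^Q1$ has a nontrivial constituent, so $c_X(Q)>0$. Hence an extremal $Q$-module $\sigma$ has $\sigma^Q=0$, and every $\phi\in\Cov_Q(\sigma)$ vanishes on $Y$. It follows that $K_X^Q(\BC)=\alpha_Y^{d_Y}R$ with $d_Y\ge1$. By (2), $K_X(\BC)=\delta_XR$.

A form in $\bigwedge^pV^*$ is fixed by a reflection $s$ exactly when its contraction with $\beta_s$ is zero. The vectors $\beta_s$ with $s\in P$ span $X^\perp$. So $(\bigwedge^pV^*)^P=\bigwedge^pX^*$, where $X^*$ is viewed as the annihilator of $X^\perp$. Dimensions of fixed spaces are unchanged by Galois conjugation. So if $U$ is a Galois conjugate of $V$, for instance $V^*$, then
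\[
(\textstyle\bigwedge^pU)^P=\bigwedge^p(U^P),\qquad\dim U^P=\dim X,\qquad\dim U^Q=\dim Y .
\]
Write $U=U^Q\oplus U'$ as a $Q$-module. Then $(U')^P$ is a line, and $(\bigwedge^iU')^P=0$ for $i\ge2$. Since $K_X^Q$ is additive,
\begin{equation}\label{eq:ext}
K_X^Q(\textstyle\bigwedge^pU)=\Big(\alpha_Y^{d_Y}R\otimes\bigwedge^pU^Q\Big)\oplus\Big(K_X^Q(U')\wedge\bigwedge^{p-1}U^Q\Big).
\end{equation}
So the two free modules in (4) agree at every prime of height one, and (4) follows.

Finally take $U=V^*$. Then $U^Q=Y^*$, and $U'$ is the space of linear forms on $V$ that vanish on $Y$. The line $(U')^P$ is spanned by the constant form $d\alpha_Y$. Multiplication maps $S\otimes U'$ onto the ideal of $Y$ in $S$. Every element of $\Cov_Q(\sigma)$ vanishes on $Y$, so the induced map
\[
\Cov_Q(\sigma\otimes U')\longrightarrow\Cov_Q(\sigma)
\]
is onto for each extremal $\sigma$. After restriction to $X$, this says that $r\,d\alpha_Y\mapsto r\alpha_Y$ maps $K_X^Q(U')$ onto $K_X^Q(\BC)$. Hence $K_X^Q(U')=\alpha_Y^{d_Y-1}R\,d\alpha_Y$, and \eqref{eq:ext} becomes
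\[
\alpha_Y^{-d_Y}K_X^Q(\textstyle\bigwedge^pV^*)=\Big(R\otimes\bigwedge^pY^*\Big)\oplus\Big(R\,\dfrac{d\alpha_Y}{\alpha_Y}\wedge\bigwedge^{p-1}Y^*\Big).
\]
The right side is the module of $p$-forms with logarithmic poles along $Y$. By \eqref{eq:ht1}, the modules $\delta_X^{-1}K_X(\bigwedge^pV^*)$ and $\Omega^p(\CA^X)$ agree at every prime of height one. Both are reflexive, so they are equal. This proves (3). \qed

\subsection*{Proof of Corollary~\ref{cor:strata}}

Take $X=V$ and $k_{H,j}=1$ for all $j\ne0$. The extremal modules for $(Z_H,V)$ are all the nontrivial characters of $Z_H$. For a character $\chi$ of $Z_H$, the module $K_V^{Z_H}(\chi)$ is therefore $\alpha_HS$ if $\chi$ is trivial and $S$ otherwise. By Theorem~\ref{thm:main}, the module
\[
K_V(U^*)=\{\,\omega\in S\otimes U^*\mid(1\otimes e_{H,0})\,\omega\in\alpha_HS\otimes U^*\text{ for all }H\in\CA\,\}
\]
is free, and $\delta_V=\prod_H\alpha_H$. The dual of $\delta_V^{-1}K_V(U^*)$ is then free as well. Localizing at the primes of height one, we see that this dual consists of the $\phi\in S\otimes U$ such that $\alpha_H$ divides $(1\otimes(1-e_{H,0}))\phi$ for every $H$. These are the maps in the statement. \qed

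\section*{Appendix}

We illustrate the results with a group that is not real; nothing above depends on this example. Let $G=G_{24}=\mathrm{PSL}_2(7)\times\{\pm1\}$, let $X$ be a reflecting plane, and use the standard weight. Denote the irreducible characters of $\mathrm{PSL}_2(7)$ by $1,3,\bar3,6,7,8$, and record the action of $-1$ by a superscript. Choose the labels so that $V^*=3^-$. Then $V=\bar3^-$, $\bigwedge^2V^*=\bar3^+$, and $\bigwedge^3V^*=1^-$. The values of $c$ are as follows.
\[
\begin{array}{c|ccccccc}
E&1^+&3^-,\ \bar3^-,\ 6^+&7^-&8^\pm&7^+&3^+,\ \bar3^+,\ 6^-&1^-\\
\midrule
c(E)&0&7&9&21/2&12&14&21
\end{array}
\]
Every character except $1^-$ has a nonzero $Z_X$-fixed vector. So $c_X=14$, and there are three extremal modules.

The arrangement $\CA^X$ has four lines with stabilizer of type $B_2$ and four with stabilizer of type $A_2$. For these, $c_X(Z_Y)$ is $2$ and $3/2$, respectively. The sum is $4\cdot2+4\cdot\frac32=14$, as Theorem~\ref{thm:add} requires.

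The recursion \eqref{eq:rec} can be run by hand with the rules
\begin{gather*}
3\otimes3=\bar3+6,\qquad3\otimes\bar3=1+8,\qquad3\otimes6=\bar3+7+8,\\
3\otimes7=6+7+8,\qquad3\otimes8=3+6+7+8
\end{gather*}
and their complex conjugates. It gives the following characters, whose degrees add up to $168=|G:Z_X|$.
\[
\begin{array}{clr}
\toprule
d&\ell_d&\ell_d(1)\\
\midrule
0&3^++\bar3^++2\cdot6^-&18\\
1&\bar3^-+8^-+2\cdot7^++2\cdot8^+&41\\
2&7^++8^++2\cdot7^-+2\cdot8^-&45\\
3&3^-+7^-+8^-+2\cdot6^+&30\\
4&6^++8^+&14\\
5&3^-+7^-&10\\
6&6^+&6\\
7&\bar3^-&3\\
8&1^+&1\\
\bottomrule
\end{array}
\]
The trivial character occurs in degree $8$, and $V$ occurs in degrees $7$ and $1$. By Corollary~\ref{cor:os}, the exponents of $\CA^X$ are $1$ and $7$, in agreement with \cite[Appendix~C]{OT}. By \cite{ABDR}, restriction of invariants to this flat is not surjective, and $\CA^X$ is not the arrangement of $C_X$.

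\end{document}
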